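\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbf B}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\pO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The elliptic kernel and the unit normal\\ of a Reifenberg flat domain.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in a Reifenberg flat chord arc domain the $BMO$ norms of the unit normal and of the logarithm of the elliptic kernel, when small, control each other linearly, up to the weak Dahlberg--Kenig--Pipher norm of the coefficients. The powers of all three norms are sharp. In particular, when the norm of the coefficients vanishes at small scales, the logarithm of the kernel is in $VMO$ if and only if the domain is chord arc with vanishing constant.
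\end{abstract}

\section{Introduction}

This paper concerns the precision with which the elliptic measure $\omega$ of an operator $\dv(A\nabla\,\cdot)$ records the oscillation of the boundary. We work in domains $\Omega\subset\R^{n+1}$, $n\ge1$, which are flat in the sense of Reifenberg. We compare the unit normal $\nu$ with the elliptic kernel $k=d\omega/d\sigma$, where $\sigma$ is the surface measure.

Let $\|\cdot\|_*$ be the $BMO$ norm, and let $\|A\|^2$ be the Carleson norm in the weak Dahlberg--Kenig--Pipher (DKP) condition. In their scale invariant form our results read
\begin{equation}\label{intro}
\|\log k\|_*\le C\big(\|\nu\|_*+\|A\|\big),\qquad
\|\nu\|_*\le C\big(\|\log k\|_*+\|A\|\big).
\end{equation}
The first inequality holds when its right hand side is small. The second holds whenever $\Omega$ is chord arc and $\omega\in A_\infty(d\sigma)$. In both, $C$ depends only on the dimension and the ellipticity.

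For the Laplacian, Jerison and Kenig \cite{jk2} proved that $\log k\in VMO$ in $C^1$ domains, and Kenig and Toro \cite{kt1} proved the same in chord arc domains with vanishing constant. They established the converse first for chord arc domains with small constant \cite{kt2}, and then for all sufficiently flat chord arc domains \cite{kt3}.

Milakis and Toro \cite{mt} took up the direct problem for H\"older coefficients. Bortz, Toro and Zhao \cite{btz1} closed a gap in the proof of their $VMO$ theorem. Perturbations satisfying a vanishing Carleson condition were treated by Escauriaza \cite{esc} and by Milakis, Pipher and Toro \cite{mpt}. Vanishing weak DKP operators in the half space were treated in \cite{btz2}. The most general direct result known to us is due to David, Li and Mayboroda \cite{dlm2}: $\|\log k\|_*$ tends to zero with the chord arc constant and $\|A\|$. Their proof gives no rate. In the half space, the estimate for weights of Bortz, Egert and Saari \cite{bes} combines with \cite{btz2} to give $\|\log k\|_*\lesssim\|A\|^{1/2}$. They suspected that the exponent in their estimate could be doubled.

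The first inequality in \eqref{intro} gives the doubled exponent for elliptic kernels, and does so in chord arc domains. The second extends the free boundary theorem of \cite{kt3} to variable coefficients and makes it quantitative. We know of no earlier converse for this class of operators, and for $n\geq2$ the linear bounds appear to be new even for the Laplacian.

Section \ref{prelim} contains the definitions and the statements. In section \ref{doubling} a compactness argument extends the optimal doubling theorem of \cite{mt} to coefficients with vanishing mean oscillation. In section \ref{linear} we compare the oscillation of the gradient of the Green function with that of certain potentials of $\nu\sigma$ and $\omega$. In section \ref{chord} we sum these estimates and prove \eqref{intro}.

Several ingredients have a history. Carleson estimates for the oscillation of the gradient of the Green function come from \cite{dlm1}. Linearizing a one phase problem by compactness is a familiar device, see \cite{ds}. The harmonicity of Riesz potentials in a suitable codimension was exploited by David, Engelstein and Mayboroda \cite{dem}. Lemma \ref{identity} plays the role of the heat flow identity of Fefferman, Kenig and Pipher \cite{fkp}, also used in \cite{bes}.

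\section{Preliminaries and results.}\label{prelim}

Unless otherwise stated, a ball $B=B(Q,r)\subset\R^{n+1}$ is centered on $\pO$. If $f$ is a function of balls, we write $f(Q,r)$ for $f(B(Q,r))$.

\begin{defn}
A domain $\Omega\subset\R^{n+1}$ is $(\delta,R)$-Reifenberg flat if for every ball $B=B(Q,r)$ with $r\le R$ there is a unit vector $e$ such that
$$\{Y\in B:(Y-Q)\cdot e>\delta r\}\subset\Omega,\qquad \{Y\in B:(Y-Q)\cdot e<-\delta r\}\subset\Omega^c.$$
It is Reifenberg flat with vanishing constant if for every $\delta>0$ this holds for some $R>0$.
\end{defn}

We always take $\delta$ so small that $\Omega$ is NTA at scales below $R/C$ (see \cite{kt1}). Let $\sigma=\HH^n|_{\pO}$, let $\kappa_n$ be the volume of the unit ball of $\R^n$, and put $D(Q,r)=\sigma(B(Q,r))/\kappa_nr^n$. If $\sigma$ is locally finite then $\nabla\chi_\Omega=\nu\sigma$, where $\nu$ is the inner unit normal. The divergence theorem in $\Omega\cap B$ then gives
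\begin{equation}\label{flux}
D(B)\fint_B\nu\,d\sigma=e+O(\delta).
\end{equation}
In particular $D(B)\ge1-C\delta$.

\begin{defn}
A Reifenberg flat domain is chord arc if $D$ is bounded on the balls of radius at most $r_0$, for some $r_0>0$. It is chord arc with vanishing constant if it is Reifenberg flat with vanishing constant and $\sup_QD(Q,r)\to1$ as $r\to0$.
\end{defn}

We write $f_B=\fint_Bf\,d\sigma$ and
$$\|f\|_{*,R}=\sup_{Q\in\pO,\ r\le R}\fint_{B(Q,r)}|f-f_{B(Q,r)}|\,d\sigma .$$
We say that $f\in VMO$ if $\|f\|_{*,R}\to0$ as $R\to0$.

The matrix $A$ is real and measurable, not necessarily symmetric, and satisfies $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$. With $A_B$ its mean over $\Omega\cap B$, we set
$$\alpha(B)^2=\fint_{\Omega\cap B}|A-A_B|^2,\qquad
\|A\|_R^2=\sup_{Q_0\in\pO,\ r\le R}\frac1{r^n}\int_0^r\!\!\int_{B(Q_0,r)}\alpha(Q,s)^2\,d\sigma(Q)\frac{ds}s .$$
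Finiteness of $\|A\|_R$ is the weak DKP condition. (In \cite{dlm2} it is stated with Whitney regions, and shown to give control of the averages over $\Omega\cap B$ as well.) In a chord arc domain $\|A\|_R\to0$ as $R\to0$ if $A$ has a modulus of continuity $w$ with $\int_0w(s)^2ds/s<\infty$. By Fubini's theorem the same is true if $|A-I|^2\dist(\cdot,\pO)^{-1}dY$ is a vanishing Carleson measure.

\begin{defn}
Let $u>0$ solve $\dv(A\nabla u)=0$ in $\{Y\in\Omega:\dist(Y,\pO)<R\}$ and vanish continuously on $\pO$. Extend $u$ by zero to $\Omega^c$. The elliptic measure associated with $u$ is the measure $\omega=\dv(A\nabla u)$ on $\pO$.
\end{defn}

When $u$ is a Green function with pole at distance at least $R$ from $\pO$, or at infinity, $\omega$ is the usual elliptic measure of the transposed operator. All our hypotheses are invariant under transposition. We say that $\omega\in A_\infty(d\sigma)$ if $\omega=k\sigma$ and
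$$J(B)=k_B\exp\big(-(\log k)_B\big)$$
is bounded on the balls of radius at most $r_0$, for some $r_0>0$.

In the following statements $\delta_0>0$ and $C$ depend only on $n$ and $\Lambda$.

\begin{thm}\label{direct}
Let $\Omega$ be $(\delta_0,R)$-Reifenberg flat with $\sigma$ locally finite, and suppose that $\|\nu\|_{*,R}+\|A\|_R\le\delta_0$. Then $\omega=k\sigma$, and for $r\le R/C$
$$\|\log k\|_{*,r}\le C\Big(\|\nu\|_{*,R}+\|A\|_R+(r/R)^{1/4}\Big).$$
\end{thm}

\begin{thm}\label{converse}
Let $\Omega$ be a $(\delta_0,R)$-Reifenberg flat chord arc domain, and suppose that $\omega\in A_\infty(d\sigma)$. Then for $r\le R$
$$\|\nu\|_{*,r}\le C\Big(\|\log k\|_{*,R}+\|A\|_R+(r/R)^{1/4}\Big).$$
\end{thm}

Neither the chord arc constant nor the $A_\infty$ constant enters Theorem \ref{converse}. If the hypotheses hold for every $R$, we obtain \eqref{intro} by letting $R\to\infty$. Harmonic measure is in $A_\infty(d\sigma)$ in every chord arc domain \cite{dj,se}. Thus, for the Laplacian with pole at infinity in a chord arc domain which is $\delta_0$-flat at all scales,
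\begin{equation}\label{laplace}
C^{-1}\|\nu\|_*\le\|\log k\|_*\le C\|\nu\|_*
\end{equation}
as soon as one of the two norms is small.

\begin{cor}\label{vmo}
Let $\Omega$ be a $(\delta_0,R)$-Reifenberg flat chord arc domain, and suppose that $\|A\|_r\to0$ as $r\to0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\omega=k\sigma$ with $\log k\in VMO$;
\item[(ii)] $\nu\in VMO$;
\item[(iii)] $\Omega$ is chord arc with vanishing constant.
\end{enumerate}
\end{cor}

\begin{remark}
The powers of the norms cannot be improved. For $\nu$ and $\log k$ this follows from \eqref{laplace}. For $A$, use coordinates $(x,t)\in\R^n\times\R$ and let $b=\eps b_0(x_1)$ with $0\ne b_0\in C_c^\infty(\R)$. In the half space take $A=(1+b)I$ and $u=t$. Then $\nu$ is constant and $k=1+b$. In $\Omega=\{t>b\}$ take $u=t-b$ and
$$A=\sqrt{1+b'^2}\begin{pmatrix}1&b'\\ b'&1+b'^2\end{pmatrix}$$
in the variables $(x_1,t)$, with $A$ the identity in the others. Then $A\nabla u=\sqrt{1+b'^2}\,e_{n+1}$ is divergence free, $k\equiv1$ and $\|\nu\|_*\simeq\eps$. In both examples $\alpha(Q,r)\lesssim\eps\min(r,r^{-1/2})$, so $\|A\|\lesssim\eps$. We make no claim about the exponent $1/4$ in the localization term.

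Neither geometric hypothesis of Theorem \ref{converse} can be dropped, even for the Laplacian. There are chord arc domains in $\R^4$ with $k\equiv1$ and $\nu\notin VMO$ (see \cite{amt}). The construction in \cite{dss} gives Reifenberg flat planar domains with rectifiable boundary and constant $k$ which are not chord arc. By \eqref{flux} their normal is not in $VMO$.
\end{remark}

We call a constant universal if it depends only on $n$ and $\Lambda$. The constants implicit in $\lesssim$ and $\simeq$ are universal. We put
$$\Theta(B)=\frac{\omega(B)}{\kappa_nr^n},\qquad \lambda(B)^2=\fint_{\Omega\cap B}|\nabla u|^2,\qquad p_B=\fint_{\Omega\cap B}\nabla u,$$
$$E(B)^2=\lambda(B)^{-2}\fint_{\Omega\cap B}|\nabla u-p_B|^2\le1 .$$
We end this section with the boundary estimates in NTA domains that we need. See \cite{cfms,jk1,k}, and \cite{kkpt} for nonsymmetric matrices.

\begin{lemma}\label{nta}
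Let $\Omega$ be $(\delta,R)$-Reifenberg flat. There is a universal $\beta>0$ such that for every ball $B$ of radius $r\le R/C$, and all $Y,Y'\in B$,
$$r^{-1}\sup_Bu\simeq\lambda(B)\simeq\Theta(B)\simeq\Theta(2B),\qquad |u(Y)-u(Y')|\lesssim\Big(\frac{|Y-Y'|}r\Big)^\beta\sup_Bu .$$
\end{lemma}

If $B'\subset B$ have comparable radii, then $E(B')\lesssim E(B)$ and $\alpha(B')\lesssim\alpha(B)$. Averaging the latter gives
\begin{equation}\label{alphapt}
\alpha(Q,r)\lesssim\|A\|_{4r}.
\end{equation}

\section{Optimal doubling for coefficients with small oscillation.}\label{doubling}

In this section $\sigma$ plays no role. The next theorem was obtained in \cite{mt} for H\"older coefficients. Its proof is soft, and we include it because the same compactness argument underlies the rest of the paper.

\begin{thm}\label{optimal}
Let $\Omega$ be Reifenberg flat with vanishing constant, and suppose that $\sup_Q\alpha(Q,r)\to0$ as $r\to0$. Then for $\tau\in(0,1)$ we have $\omega(B(Q,\tau r))/\omega(B(Q,r))\to\tau^n$ as $r\to0$, uniformly in $Q\in\pO$.
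\end{thm}

We say that $(H_\delta)$ holds if $R\ge1/\delta$, $\Omega$ is $(\delta,R)$-Reifenberg flat, and $\alpha(Q,r)\le\delta$ for $r\le1/\delta$. Let $H=\{t>0\}$.

\begin{lemma}\label{compact}
Let $(\Omega_j,A_j,u_j)$ satisfy $(H_{\delta_j})$ with $\delta_j\to0$, $0\in\pO_j$ and $\lambda_j(0,1)=1$. After rotations and along a subsequence, $\Omega_j\to H$ and $\pO_j\to\partial H$ locally in Hausdorff distance, and there is a constant matrix $A_0$ such that, with $e=e_{n+1}$,
$$(A_j-A_0)\chi_{\Omega_j}\to0,\quad \nabla u_j\to e\chi_H\ \text{ in }L^2_{\rm loc},\qquad \omega_j\rightharpoonup(A_0e\cdot e)\,\HH^n|_{\partial H}.$$
\end{lemma}

\begin{proof}
The convergence of the domains and of the matrices follows from $(H_{\delta_j})$. Extend $A_j$ by $A_0$ outside $\Omega_j$. By Lemma \ref{nta} we may assume that $u_j\to u_\infty$ locally uniformly and weakly in $W^{1,2}_{\rm loc}$. The limit is nonnegative, vanishes outside $H$ and solves $\dv(A_0\nabla u_\infty)=0$ in $H$. Hence $u_\infty=ct_+$. For $0\le\varphi\in C_c^\infty$,
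$$\int\varphi A_j\nabla u_j\cdot\nabla u_j=-\int u_jA_j\nabla u_j\cdot\nabla\varphi\longrightarrow\int\varphi A_0\nabla u_\infty\cdot\nabla u_\infty .$$
Therefore $\int\varphi A_j\nabla(u_j-u_\infty)\cdot\nabla(u_j-u_\infty)\to0$. So the gradients converge strongly, $c=1$, and $\omega_j\rightharpoonup\dv(A_0e\chi_H)$.
\end{proof}

To blow up at a ball means to map it to $B(0,1)$, normalize $u$, and apply this lemma. From now on $o(1)$ denotes a quantity which tends to zero with $\delta$, uniformly in $\Omega$, $A$, $u$ and the balls or points involved.

\begin{cor}\label{slow}
Assume $(H_\delta)$. If $B'\subset B$ have radii $r'\le r\le10^3$, then $E(B)=o(1)$ and
$$\Big|\log\frac{\lambda(B')}{\lambda(B)}\Big|+\Big|\log\frac{\Theta(B')}{\Theta(B)}\Big|\le o(1)\Big(1+\log\frac r{r'}\Big).$$
\end{cor}

\begin{proof}
For $E$, and for $r'\ge r/4$, argue by contradiction and blow up at $B$. This works for any fixed bound on $r$. In general, double $B'$ until its radius lies in $[r,2r)$, and compare the resulting ball and $B$ with $3B$.
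\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
If $r_j\to0$, the data rescaled at $B(Q_j,r_j)$ satisfy $(H_{\delta_j})$ for some $\delta_j\to0$. Apply Lemma \ref{compact}.
\end{proof}

\section{Linear estimates on Reifenberg flat domains.}\label{linear}

In this section and the next, $\|A\|=\|A\|_{1/\delta}$ and $\|\cdot\|_*=\|\cdot\|_{*,1/\delta}$. We say that $(H'_\delta)$ holds if $(H_\delta)$ holds, $\Omega$ is chord arc, $\|A\|\le\delta$, and $|\log(D(B')/D(B))|\le\delta$ whenever $B'\subset B$ and $r/4\le r'\le r\le10^3$. We assume $(H'_\delta)$, with $\delta$ small, throughout this section. As in Corollary \ref{slow},
\begin{equation}\label{Dslow}
|\log(D(B')/D(B))|\lesssim\delta\,(1+\log(r/r'))\qquad\text{for } B'\subset B,\ r\le100 .
\end{equation}
The density $D$ itself may be large.

We regard $\R^{n+1}$ as the subspace $\{z=0\}$ of $\R^{n+3}=\{X=(Y,z):z\in\R^2\}$, and denote balls of $\R^{n+3}$ by $\BB$. Let $\rho(X)=\dist(X,\pO)$. Let $B_X$ be the ball of radius $\rho(X)$ centered at a point of $\pO$ nearest to $X$. For $B=B(Q,r)$ let $X_B=(Q,(r,0))$.

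Let $\Gamma=c|X|^{-n-1}$ be the fundamental solution of $-\Delta$ in $\R^{n+3}$. Given $Q_0\in\pO$, take a standard cutoff $\zeta\in C_c^\infty(B(Q_0,2))$ equal to $1$ on $B(Q_0,1)$. For a measure $\mu$ on $\pO$ put
$$\wh\mu(X)=\int\Gamma(X-P)\zeta(P)\,d\mu(P).$$
This function is harmonic off $\pO$. We only consider $X\in\BB(Q_0,\sqrt\delta)\setminus\pO$, and we define
$$V=\wh{\nu\sigma},\qquad N=\frac V{|V|},\qquad g=\log\frac{\wh\omega}{|V|}.$$
Thus $N$ is a smoothed normal, and $e^g$ is a smoothed density of $\omega$ with respect to flat measure. The idea is that each of $\nabla N$ and $\nabla g$ is, on average, equivalent to $E/\rho$.

Let $B=B(Q,r)\subset B(Q_0,3\sqrt\delta)$ and $|X-Q|\lesssim r\lesssim\rho(X)$. Cut off the kernel near $X$, away from $\pO$, and use a dyadic partition of unity. Near $\pO$ we then have
\begin{equation}\label{psi}
\zeta\,\Gamma(X-\cdot)=\sum_i\psi_i,\qquad \psi_i\in C_c^\infty(2^iB),\qquad|\psi_i|+2^ir|\nabla\psi_i|\lesssim(2^ir)^{-n-1}.
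\end{equation}
Here and below such sums run over the $i\ge0$ with $2^ir\le10$.

\begin{lemma}\label{size}
We have $4\pi\rho|V|=1+o(1)$, and
$$4\pi\rho\,\wh\sigma=(1+o(1))D(B_X),\qquad 4\pi\rho\,\wh\omega=(1+o(1))\Theta(B_X).$$
Along a blow up at balls contained in $B(Q_0,3\sqrt{\delta_j})$, the rescaled $V$ converges to $eV_\infty$ locally uniformly off $\partial H$, where $V_\infty=(4\pi\dist(\cdot,\partial H))^{-1}$.
\end{lemma}

\begin{proof}
Blow up at $B$. Then $\nu\sigma=\nabla\chi_\Omega$ tends to $e\HH^n|_{\partial H}$ as a distribution. The measures $\omega/\Theta(B)$ and $\sigma/D(B)$ tend to $\HH^n|_{\partial H}$, by Lemma \ref{compact} and \eqref{Dslow} respectively. The action of each of these three measures on $\psi_i$ is $O(2^{-3i/4})$. For the first this follows from $\int\psi_i\nu\,d\sigma=-\int_\Omega\nabla\psi_i$, and for the others from Corollary \ref{slow} and \eqref{Dslow}. So the potentials converge. Since $\partial H$ has codimension three, $\Gamma*\HH^n|_{\partial H}=V_\infty$. The first assertions follow by contradiction, with $B=B_X$.
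\end{proof}

Define
$$\wh E(Q,r)^2=r+\sum_i2^{-i}E(Q,2^ir)^2,\qquad\wh\alpha(Q,r)^2=r+\sum_i2^{-i}\alpha(Q,2^ir)^2 .$$
Both are $o(1)$ for $r\le\sqrt\delta$, and $\wh\alpha(Q,r)^2\lesssim\|A\|^2+r$. Moreover
\begin{equation}\label{recursion}
\wh E(Q,r)^2=E(Q,r)^2+\tfrac12\wh E(Q,2r)^2,
\end{equation}
so $\wh E$ takes comparable values on nearby balls of comparable radii. The same holds for $\wh\alpha$.

\begin{lemma}\label{upper}
We have $\rho\,(|\nabla N|+|\nabla g|)\lesssim\wh E(B_X)+\wh\alpha(B_X)$.
\end{lemma}

\begin{proof}
For a ball $B$ as in \eqref{psi} put $p=p_B$, $e=p/|p|$, $a=A_Be\cdot e$ and
$$G=\frac{\nabla u-p}{|p|}\chi_\Omega,\qquad F=\frac{(A-A_B)\nabla u}{|p|}.$$
By Corollary \ref{slow}, $|p|\simeq\lambda(B)$ and $\lambda(2^iB)\lesssim2^{i/10}\lambda(B)$. Comparing means on consecutive balls we obtain
\begin{equation}\label{growth}
\Big(\fint_{2^iB}|G|^2\Big)^{1/2}\lesssim2^{3i/5}\wh E(B),\qquad\fint_{2^iB}|F|\lesssim2^{3i/5}\wh\alpha(B).
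\end{equation}
Consider the measures $T_1=(\nu-(\nu\cdot e)e)\sigma$ and $T_2=\omega/|p|-a(\nu\cdot e)\sigma$. Since $e\chi_\Omega+G=\nabla u/|p|$ is a gradient and $\omega=\dv(A\nabla u)$,
\begin{equation}\label{T}
T_1=\partial_eG-\nabla(G\cdot e),\qquad T_2=A_Be\cdot T_1+\dv(A_BG+F).
\end{equation}
With $\xi_l=\wh T_l/(V\cdot e)$ we have
\begin{equation}\label{Ng}
N=\frac{e+\xi_1}{\sqrt{1+|\xi_1|^2}},\qquad g=\log|p|+\log\frac{a+\xi_2}{\sqrt{1+|\xi_1|^2}}.
\end{equation}
Now take $B=B_X$, of radius $r=\rho(X)$. On $\BB(X,r/2)$ we have $V\cdot e\simeq1/r$ by Lemma \ref{size}. There also $|\wh T_1|+|\wh T_2|\lesssim(\wh E(B)+\wh\alpha(B))/r$, by \eqref{psi}, \eqref{growth} and \eqref{T}. The interior gradient estimate for harmonic functions finishes the proof.
\end{proof}

The next lemma is the opposite estimate. In it $\Xi$ stands for either $N$ or $g$, and
$$\gamma(B)^2=r^{-n-1}\int_{\BB(X_B,r/2)}|\nabla\Xi|^2dX .$$

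\begin{lemma}\label{lower}
There is a universal $C_0$ with the following property. Given $\tau\in(0,1/10)$ there is $C_\tau$ such that, if $\delta$ is small depending on $\tau$, and $B=B(Q,r)$ with $|Q-Q_0|\le\delta$ and $r\le\delta$, then
$$E(B)^2\le\tau\wh E(B)^2+C_0\tau\fint_{2B}E(P,\tau r)^2d\sigma(P)+C_\tau\big(\wh\alpha(B)^2+\gamma(B)^2\big).$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\delta_j\to0$ and $C_\tau=j$. Put $\eps_j=\wh E(B_j)$. Then $\eps_j\to0$ and $\wh\alpha(B_j)+\gamma(B_j)=o(\eps_j)$. Blow up at $B_j$, arranging that $p_{B_j}=e=e_{n+1}$, and use the notation of the previous proof.

By \eqref{growth}, $F_j/\eps_j\to0$ in $L^1_{\rm loc}$, and along a subsequence $G_j/\eps_j\rightharpoonup G_\infty$ in $L^2_{\rm loc}$. The limit vanishes outside $H$ and has integral zero on $B(0,1)$. Its quadratic mean on $B(0,s)$ is $O(s^{3/5})$ for $s\ge1$. In $H$ we have $G_\infty=\nabla w$ with $\dv(A_0\nabla w)=0$.

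\emph{Step 1: $G_\infty=0$.} Let $T_1^\infty$ and $T_2^\infty$ be given by \eqref{T} with $G_\infty$, $A_0$ and $F=0$. By \eqref{psi} and \eqref{growth}, the harmonic functions $\wh T_l/\eps_j$ converge on $\{z\ne0\}$ to $\Gamma*T_l^\infty$. This limit is locally integrable in $\R^{n+3}$, because $\nabla\Gamma$ is.

Let $l=1$ if $\Xi=N$, and $l=2$ if $\Xi=g$. Since $\gamma(B_j)=o(\eps_j)$, \eqref{Ng} shows that $(\Gamma*T_l^\infty)/V_\infty$ is constant on an open ball. By analyticity it is constant on the connected set $\{z\neq0\}$. Taking the Laplacian in $\R^{n+3}$ we get
\begin{equation}\label{bc}
T_l^\infty=c\,\HH^n|_{\partial H}.
\end{equation}

Mollification in the tangential variables $x$ preserves \eqref{bc}, the equation and the growth bound. By the equation it makes $w$ smooth up to $\partial H$. For such $w$,
$$T_1^\infty=\nabla_xw\;\HH^n|_{\partial H},\qquad T_2^\infty=b\cdot\nabla w\;\HH^n|_{\partial H},\qquad b=A_0e+A_0^Te-ae ,$$
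where $b\cdot e=a=A_0e\cdot e>0$. A solution in $H$ which is constant on $\partial H$ and grows sublinearly is constant, as one sees by a linear change of variables and odd reflection.

If $l=1$, it follows that $\nabla_xw$ is constant, and the equation shows that $w$ is affine. If $l=2$, it follows that $b\cdot\nabla w\equiv c$. Then $w-ct/a$ is constant on lines parallel to $b$. It therefore extends to an entire solution whose gradient grows sublinearly, and again $w$ is affine. So every tangential mollification of $G_\infty$ is constant in $H$. Hence $G_\infty$ is constant in $H$, and the constant is zero.

\emph{Step 2: the energy.} On compact subsets of $H$ the functions $w_j=(u_j-t)/\eps_j$ satisfy
$$\dv(A_j\nabla w_j)=-\dv\big((A_j-(A_j)_{B_j})e/\eps_j\big).$$
The field on the right tends to zero in $L^2_{\rm loc}(H)$, and $\nabla w_j\rightharpoonup0$. By Rellich's theorem and Caccioppoli's inequality,
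\begin{equation}\label{interior}
G_j/\eps_j\to0\quad\text{in }L^2_{\rm loc}(H).
\end{equation}
Cover $B(0,1)\cap\{|t|\le\tau/8\}$ by balls $B'\subset B(0,2)$ of radius $\tau/2$, centered on $\pO_j$, with bounded overlap. A fixed proportion of each $B'$ lies in $\{t>\tau/8\}$. Estimating $|p_{B'}-e|$ on that part and using \eqref{interior}, we find
$$\int_{B'}|G_j|^2\lesssim\tau^{n+1}E(B')^2+o(\eps_j^2)\lesssim\tau^{n+1}\fint_{B'}E(P,\tau)^2d\sigma+o(\eps_j^2).$$
By \eqref{Dslow}, $\sigma(B')\simeq\tau^n\sigma(B(0,2))$ for large $j$. Summing over $B'$ and using \eqref{interior} again gives
$$E(0,1)^2\le C_0\tau\fint_{B(0,2)}E(P,\tau)^2d\sigma+o(\eps_j^2)$$
with $C_0$ universal. For large $j$ the last term is less than $\tau\eps_j^2$, a contradiction.
\end{proof}

We now sum over locations and scales. A positive function $W$ on the balls of radius at most $1$ is an \emph{admissible weight} if $WD\le2$ and
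$$\tfrac12(r'/r)^{1/4}\le W(B')/W(B)\le2(r/r')^{1/4}\qquad\text{for }B'\subset B.$$
Note that $W\lesssim1$. We set
\begin{align*}
\CC_W[E](r)&=\sup_{Q_0}r^{-n}\int_0^r\!\!\int_{B(Q_0,r)}W(Q,s)E(Q,s)^2\,d\sigma(Q)\frac{ds}s,\\
[\nabla\Xi]_W(r)&=\sup_{Q_0}r^{-n}\int_{\BB(Q_0,r)}W(B_X)\,\wh\sigma\,|\nabla\Xi|^2\,dX,\\
S_W(r)&=\CC_W[E](r)+\sup_Q\wh E(Q,r)^2+\|A\|^2+r .
\end{align*}
In the second line the potentials are those attached to $Q_0$. The first two definitions apply to other functions as well. We omit $W$ when $W=1$.

\begin{lemma}\label{sum}
Given $\eps>0$ there is $C_\eps$ such that, for small $\delta$, admissible $W$, $\Xi\in\{N,g\}$ and $r\le\delta$,
\begin{align}
[\nabla\Xi]_W(6r)&\lesssim S_W(r),\label{sumup}\\
\CC_W[E](r)&\le\eps\sup_Q\wh E(Q,r)^2+C_\eps\big([\nabla\Xi]_W(3r)+\|A\|^2+r\big).\label{sumlow}
\end{align}
\end{lemma}

\begin{proof}
Iterate \eqref{recursion} until the radius reaches $(r/2,r]$. Since $\sum2^{-i}2^{i/4}<\infty$, we get for $0\le s_0<r$
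\begin{equation}\label{hardy}
\int_{s_0}^r(W\wh E^2)(Q,s)\frac{ds}s\lesssim\int_{s_0}^r(WE^2)(Q,s)\frac{ds}s+(W\wh E^2)(Q,r).
\end{equation}
The same holds for $\alpha$. Hence $\CC_W[\wh E](r)\lesssim S_W(r)$ and $\CC_W[\wh\alpha](r)\lesssim\|A\|^2+r$.

In Lemma \ref{upper} we may replace $B_X$ by any $B(Q,s)$ with $Q\in B_X$ and $2\rho\le s\le4\rho$. Average over these balls and note that $\wh\sigma\rho^{-2}\simeq\sigma(B_X)\rho^{-n-3}$. Fubini's theorem and a covering by boundedly many balls give $[\nabla\Xi]_W(6r)\lesssim\CC_W[\wh E+\wh\alpha](24r)$. The scales below $r$ contribute $O(S_W(r))$ by the previous paragraph. So do the scales between $r$ and $24r$, because $WD\le2$. This proves \eqref{sumup}.

Define $I(s_0)$ like $\CC_W[E](r)$, but with $s$ restricted to $(s_0,r)$. Since $D$ is bounded, $I(s_0)$ grows at most logarithmically as $s_0\to0$. Multiply the inequality of Lemma \ref{lower} for $B(Q,s)$ by $W(Q,s)$ and integrate. For the first term on the right use \eqref{hardy}. For the second use $W(Q,s)\lesssim\tau^{-1/4}W(P,\tau s)$, Fubini's theorem, and a covering of $\pO\cap B(Q_0,3r)$ by boundedly many balls of radius $r$. For $\gamma$ use Fubini's theorem and Lemma \ref{size}. The result is
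$$I(s_0)\le C\tau^{3/4}I(\tau s_0)+C\tau\sup_Q\wh E(Q,r)^2+CC_\tau\big([\nabla\Xi]_W(3r)+\|A\|^2+r\big).$$
Choose $\tau$ small, iterate, and let $s_0\to0$.
\end{proof}

\begin{cor}\label{unweighted}
Suppose that $D\le2$ on the balls of radius at most $1$. Let $\eta>0$ satisfy $\eta\ge\|A\|$, and put $h(r)=\eta^2+r^{1/2}$. Assume that for one $\Xi\in\{N,g\}$ we have $[\nabla\Xi](3r)\le Lh(r)$ for all $r\le\delta$. Then, with $L'=L+\delta^{-1/2}$, for all $r\le\delta$
$$[\nabla N](6r)+[\nabla g](6r)+\sup_{\BB(Q_0,6r)}\rho^2\big(|\nabla N|^2+|\nabla g|^2\big)\lesssim L'h(r).$$
\end{cor}

\begin{proof}
Let $Z=\sup_{r\le\delta}\CC[E](r)/h(r)$, which is finite by \eqref{sumlow}. We have $E(Q,r)^2\lesssim\CC[E](4r)$ for $r\le\delta/4$, and $1\lesssim\delta^{-1/2}h(r)$ for larger $r$. Since $h(2^ir)\le2^{i/2}h(r)$, it follows that $\wh E(Q,r)^2\lesssim(Z+\delta^{-1/2})h(r)$. Now \eqref{sumlow}, with a small universal $\eps$, gives $Z\lesssim L'$. Apply \eqref{sumup} and Lemma \ref{upper}.
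\end{proof}

\section{The kernel and the normal on chord arc domains.}\label{chord}

In this section we pass from square functions to mean oscillations. We first prove Theorem \ref{direct}. We then prove Theorem \ref{converse} when $\|\nu\|_*$ is already known to be small, and finally remove that assumption.

Assume $(H'_\delta)$. For $f\in L^1_{\rm loc}(\sigma)$ let $\overline f=\wh{f\sigma}/\wh\sigma$. This is an average of $f$ against a probability measure. By \eqref{psi}, \eqref{Dslow} and differentiation of the kernel, for every constant $c$
\begin{equation}\label{average}
\rho|\nabla\overline f|\lesssim\overline{|f-c|}\lesssim\sum_i2^{-3i/4}\fint_{2^iB_X}|f-c|\,d\sigma .
\end{equation}
We write $\overline k=\wh\omega/\wh\sigma$ even before we know that $\omega\ll\sigma$. With $y=|\overline\nu|\le1$,
\begin{equation}\label{split}
\overline\nu=yN,\qquad g=\log\overline k-\log y,\qquad y=\frac{1+o(1)}{D(B_X)} .
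\end{equation}
For a function $\Phi$ we put
$$U=\wh\sigma\,\Phi(\overline f),\qquad q=\wh\sigma\sum_{i=1}^{n+3}\nabla^2\Phi(\overline f)(\partial_i\overline f,\partial_i\overline f).$$
If $f=\nu$ and $\Phi(\xi)=\phi(|\xi|)$, then
\begin{equation}\label{radial}
q=\wh\sigma\big(\phi''(y)|\nabla y|^2+y\phi'(y)|\nabla N|^2\big).
\end{equation}

\begin{lemma}\label{identity}
Let $0\le\varphi\in C_c^\infty(\BB(Q_0,\sqrt\delta))$.

(a) Suppose that $\Phi$ is smooth and convex on an open convex set containing the values of $f$, and that $\Phi(f)\in L^1_{\rm loc}(\sigma)$. Then
\begin{equation}\label{id}
\int\varphi q\,dX=\int\varphi\,\Phi(f)\,d\sigma+\int U\Delta\varphi\,dX .
\end{equation}
The same holds if $f=\nu$ and $\Phi$ is any function smooth away from the origin.

(b) Let $\omega=k\sigma+\omega_s$ be the Lebesgue decomposition, let $k_0>0$, and let $\Phi(t)=t/k_0-1-\log(t/k_0)$. Form $U$ and $q=\wh\sigma|\nabla\log\overline k|^2$ from $\overline k$. If $q$ is integrable near the support of $\varphi$, then
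$$\int\varphi\,\Phi(k)\,d\sigma+\frac1{k_0}\int\varphi\,d\omega_s\le\int\varphi q\,dX-\int U\Delta\varphi\,dX .$$
\end{lemma}

\begin{proof}
Since $\wh\sigma$ and $\wh\sigma\overline f$ are harmonic off $\pO$, we have $\Delta U=q$ there. The set $\pO$ has locally finite $\HH^n$ measure, so it is polar in $\R^{n+3}$. We use the classical fact that a nonnegative superharmonic function extends superharmonically across a closed polar set \cite[Theorem 5.2.1]{ag}.

In (a), the function $\wh{\Phi(f)\sigma}-U$ is nonnegative by Jensen's inequality, and its Laplacian off $\pO$ is $-q\le0$. Hence it extends. So $q$ is locally integrable, and $\le$ holds in \eqref{id}.

Conversely, let $q$ be integrable on a bounded neighborhood $O$ of the support of $\varphi$, and let $\ell\le\Phi$ be affine. The function $U-\wh\sigma\ell(\overline f)+\Gamma*(q\chi_O)$ is nonnegative and harmonic in $O\setminus\pO$. Its extension is superharmonic, that is, $q-\Delta U\ge\ell(f)\sigma$ as measures in $O$. The supremum over a suitable countable family of $\ell$ gives $\ge$ in \eqref{id}. In (b) the same argument gives $q-\Delta U\ge(1-1/c)\,\omega/k_0-(\log c)\sigma$ for all $c>0$, and we take the supremum over rational $c$.

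Finally, $|\overline\nu|$ is bounded below by \eqref{split}. So when $f=\nu$ we may modify $\Phi$ near the origin and write it, near the closed unit ball, as a difference of smooth convex functions.
\end{proof}

Let $\varphi_r$ be a cutoff equal to $1$ on $\BB(Q_0,r)$ and supported in $\BB(Q_0,2r)$, with $|\Delta\varphi_r|\lesssim r^{-2}$. Put $B=B(Q_0,r)$. Two remarks control the last term in \eqref{id}. First, since $\rho\ge|z|$,
\begin{equation}\label{integrable}
\int_{\BB(Q_0,2r)}\rho^{-1}(r/\rho)^{1/2}dX\lesssim r^{n+2}.
\end{equation}
Second, for any $\Xi$ smooth off $\pO$ and $X\in\BB(Q_0,2r)$,
\begin{equation}\label{path}
|\Xi(X)-\Xi(X_B)|\lesssim\log\frac{4r}{\rho(X)}\,\sup_{\BB(Q_0,4r)}\rho|\nabla\Xi| .
\end{equation}
To see this, move $z$ radially until $|z|=2r$, and then go to $X_B$ within $\{|z|\ge r\}$.

\begin{cor}\label{bessel}
Let $r\le6\delta$ and $B=B(Q_0,r)$. Then
$$\int_{\BB(Q_0,r)}\wh\sigma|\nabla\overline\nu|^2\lesssim\|\nu\|_*^2\,\sigma(B).$$
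If $\omega=k\sigma$ and $\|\log k\|_*\le\delta$, then also
$$\int_{\BB(Q_0,r)}\wh\sigma|\nabla\log\overline k|^2\lesssim\|\log k\|_*^2\,\sigma(B).$$
\end{cor}

\begin{proof}
If $\Phi\ge0$ is convex then $0\le U\le\wh{\Phi(f)\sigma}$. So \eqref{id}, Fubini's theorem and \eqref{Dslow} give
$$\int\varphi_rq\lesssim\sigma(B)\sum_i2^{-3i/4}\fint_{2^iB}\Phi(f)\,d\sigma.$$
Take $\Phi(\xi)=|\xi-\nu_B|^2$, or $\Phi$ as in Lemma \ref{identity}(b) with $\log k_0=(\log k)_B$. By the John--Nirenberg inequality the $i$-th mean is at most $C2^{i/2}\|\nu\|_*^2$, respectively $C2^{i/2}\|\log k\|_*^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{direct}]
Fix a small universal $\delta$, take $\delta_0$ much smaller, and rescale so that $R=1/\delta_0$. By \eqref{flux}, $D=1+O(\delta_0)$. Together with \eqref{alphapt} this gives $(H'_\delta)$. Let $\eta\in(0,\delta_0]$ be any upper bound for $\|\nu\|_{*,R}+\|A\|_R$, and let $h(r)=\eta^2+r^{1/2}$.

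Since $y\ge1/2$, we have $|\nabla N|+|\nabla\log y|\lesssim|\nabla\overline\nu|$. By Corollary \ref{bessel}, Corollary \ref{unweighted} applies with $\Xi=N$ and $L\lesssim1$. Also $\rho|\nabla\overline\nu|\lesssim\eta$ by \eqref{average}. Thus by \eqref{split}, for $r\le\delta$,
$$[\nabla\log\overline k](6r)+\sup_{\BB(Q_0,6r)}\rho^2|\nabla\log\overline k|^2\le C_\delta h(r).$$
By Lemma \ref{upper} the supremum is also $o(1)$.

Let $B=B(Q_0,r)$ and $k_0=\overline k(X_B)\simeq\Theta(B)$, and take $\Phi$ as in Lemma \ref{identity}(b). Since $e^s-1-s\le s^2e^{|s|}$, \eqref{path} gives $U\le C_\delta h(r)\rho^{-1}(r/\rho)^{1/2}$ on $\BB(Q_0,2r)$. Lemma \ref{identity}(b) and \eqref{integrable} yield
$$\int_B\Phi(k)\,d\sigma+\frac{\omega_s(B)}{k_0}\le C_\delta h(r)r^n .$$
If $\delta_0$ is small, this gives $\omega_s(B)\le\omega(B)/2$ for all small balls. Hence $\omega_s=0$, by differentiation of measures. Finally $|\log(k/k_0)|\lesssim\Phi(k)^{1/2}+\Phi(k)$, so
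$$\fint_B|\log(k/k_0)|\,d\sigma\le C_\delta(\eta+r^{1/4}).\qedhere$$
\end{proof}

We turn to the converse. In \eqref{split} the term $\log y$ accounts for the difference between $\sigma$ and flat measure. When $\|\nu\|_*$ is small this term is of second order, and it can be absorbed.

\begin{lemma}\label{smallconverse}
There is a universal $\delta>0$ with the following property. Assume $(H'_\delta)$, $\|\nu\|_*\le\delta$, $\omega=k\sigma$ and $\|\log k\|_*+\|A\|\le\eta\le\delta$. Then $\|\nu\|_{*,r}\lesssim\eta+r^{1/4}$ for $r\le\delta$.
\end{lemma}

\begin{proof}
We may assume that $\eta>0$. Let $h(r)=\eta^2+r^{1/2}$, and let $L$ be the least constant such that $[\nabla g](3r)\le Lh(r)$ for $r\le\delta$. It is finite, by Corollary \ref{bessel} and Corollary \ref{unweighted} with $\Xi=N$. We now apply Corollary \ref{unweighted} with $\Xi=g$ and $L'=L+\delta^{-1/2}$.

Let $B=B(Q_0,r)$ with $r\le\delta$, let $e=N(X_B)$, and take $\Phi(\xi)=|\xi|-e\cdot\xi$. Then $q=|V||\nabla N|^2$ and $U=|V||N-e|^2/2$. By \eqref{id}, \eqref{path} and \eqref{integrable},
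\begin{equation}\label{nuosc}
\fint_B|\nu-\nu_B|^2d\sigma\le2\fint_B\Phi(\nu)\,d\sigma\lesssim L'h(r).
\end{equation}
The left hand side obeys this bound trivially when $r>\delta$. So \eqref{average} gives
$$1-y\le1-y^2\le\overline{|\nu-\nu_{B_X}|^2}(X)\lesssim\min\{\delta^2,\,L'h(\rho)\}.$$

Next take $\Phi(\xi)=(1-|\xi|)^2$, so that $\Phi(\nu)=0$. By \eqref{radial} and \eqref{id},
$$2\int\varphi_{3r}\wh\sigma|\nabla y|^2=2\int\varphi_{3r}\wh\sigma\,y(1-y)|\nabla N|^2+\int\wh\sigma(1-y)^2\Delta\varphi_{3r}\lesssim\delta^2L'h(r)r^n .$$
By \eqref{split} and Corollary \ref{bessel} we conclude that $L\le C+C\delta^2(L+\delta^{-1/2})$. Hence $L\lesssim1$ for a small fixed $\delta$, and \eqref{nuosc} proves the lemma.
\end{proof}

The next lemma shows that the chord arc constant improves by itself. For the Laplacian, \cite{kt3} relies at this stage on bounds for the gradient of a harmonic function, which have no counterpart here. We use instead that $\wh\sigma y^{-K}$ is, for large $K$, subharmonic on average up to small errors.

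\begin{lemma}\label{density}
Given $\eps>0$ there is $\delta=\delta(\eps,n,\Lambda)>0$ such that, if $(H'_\delta)$ holds, $\omega=k\sigma$ and $\|\log k\|_*\le\delta$, then $D\le1+\eps$ on all balls of radius at most $1$.
\end{lemma}

\begin{proof}
Let $m<\infty$ be the supremum of $D$ over these balls. We may assume that $m\ge1$. Let $K$ be large, and let $\delta$ be small depending on $K$. In this proof $o(1)$ may depend on $K$, but implicit constants depend neither on $K$ nor on $m$.

By \eqref{Dslow} the weight $W=m^{-1}(D/m)^K$ is admissible. Take $\Phi(\xi)=m^{-1}(m|\xi|)^{-K}$. By \eqref{split} and Lemma \ref{size}, $\Phi(\overline\nu)=(1+o(1))W(B_X)$ and $U\lesssim1/\rho$. By \eqref{radial} and \eqref{id},
\begin{equation}\label{Kid}
K\int\varphi\,U\big((K+1)|\nabla\log y|^2-|\nabla N|^2\big)=m^{-K-1}\int\varphi\,d\sigma+\int U\Delta\varphi .
\end{equation}
Let $r\le\delta$. For $\varphi=\varphi_{3r}$ the right hand side is $O(r^n)$. With \eqref{sumup} this gives
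$$[\nabla\log y]_W(3r)\lesssim K^{-2}+K^{-1}S_W(r).$$
Since $W\le1/m$, Corollary \ref{bessel} gives $[\nabla\log\overline k]_W(3r)\lesssim\delta^2$. Hence, by \eqref{split} and \eqref{sumlow} with $\Xi=g$,
$$S_W(r)\lesssim K^{-2}+K^{-1}S_W(r)+o(1).$$
The number $S_W(r)$ is finite. This follows from \eqref{sumlow} with $\Xi=N$ and Corollary \ref{bessel}, because $|\nabla N|\le2m|\nabla\overline\nu|$. Therefore
\begin{equation}\label{Ksmall}
[\nabla N]_W(6r)\lesssim S_W(r)\lesssim K^{-2}\qquad\text{for }r\le\delta .
\end{equation}

Now choose $B=B(Q_0,r)$ with $r\le\delta$ and $D(B)=(1-o(1))m$. This is possible because, by \eqref{Dslow}, shrinking a nearly extremal ball to radius $\delta$ changes $\log D$ by $O(\delta\log(1/\delta))$. Use \eqref{Kid} with $\varphi=\varphi_r$, drop the term with $\nabla\log y$, and apply \eqref{Ksmall}. We get
$$-\int U\Delta\varphi_r\lesssim(m^{-K}+K^{-1})r^n .$$
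On the other hand $U=(\wh\sigma/m)(my)^{-K}$. On $\BB(Q_0,2r)$ we have $(my)^{-K}\le2$ and $|\log(my)|\le o(1)\log(4r/\rho)$. So by \eqref{integrable}
$$-\int U\Delta\varphi_r=-\frac1m\int\wh\sigma\Delta\varphi_r+o(1)r^n=\frac1m\int\varphi_r\,d\sigma+o(1)r^n\ge(\kappa_n-o(1))r^n .$$
For large $K$ it follows that $m^K\le C$ with $C$ universal. Take $K$ so large that also $C^{1/K}\le1+\eps$.
\end{proof}

To verify $(H'_\delta)$ we need the John--Nirenberg inequality for $\sigma$. The last lemma makes its constants independent of the chord arc constant.

\begin{lemma}\label{sigmadoubling}
Under the hypotheses of Theorem \ref{converse}, if $\eta=\|\log k\|_{*,R}$ is less than a small universal constant, then $\sigma(B)\lesssim\sigma(\frac12B)$ for all balls of radius at most $R/C$.
\end{lemma}

\begin{proof}
Two distinct spheres meet in an $\HH^n$-null set, so only countably many spheres have positive $\sigma$ measure. We discard their centers. The remaining centers are dense in $\pO$, so it suffices to treat them. We only consider radii at most $R/C$, so that $\omega$ is doubling. Write $c_B=(\log k)_B$, and let $J^*$ be the supremum of $J(B)$. It is finite, because $\omega\in A_\infty(d\sigma)$ and both measures are doubling.

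Insert between $\frac12B$ and $B$ concentric balls whose measures double successively. This gives
$$|c_B-c_{\frac12B}|\le2\eta\Big(1+\log_2\frac{\sigma(B)}{\sigma(\frac12B)}\Big).$$
As $J(B)=\omega(B)e^{-c_B}/\sigma(B)$, for $\eta\le1/10$ we deduce
\begin{equation}\label{Jstep}
\frac{\sigma(B)}{\sigma(\frac12B)}\lesssim\Big(\frac{J(\frac12B)}{J(B)}\Big)^2\le\Big(\frac{J^*}{J(B)}\Big)^2 .
\end{equation}
Since $J\ge1$, it is enough to bound $J^*$.

Suppose that $J^*>2L$, with $L$ large. Choose $B_0=B(Q_0,r)$ with $J(B_0)\ge J^*/2$, and put $c_0=c_{B_0}$. For $Q\in\frac14B_0$ consider the balls $B(Q,\frac34\,2^{-j}r)$, $j\ge0$. The first of them lies between $\frac12B_0$ and $B_0$, so by \eqref{Jstep} it satisfies $|c_B-c_0|\lesssim\eta$. For almost every $Q$ we have $J\to1$ along this sequence. Let $B_Q$ be the first ball in it with $J(B)\le J^*/L$ or $|c_B-c_0|>1$.

Applying \eqref{Jstep} to the preceding ball, if there is one, we get $|c_{B_Q}-c_0|\le1+CL^2\eta$. This is at most $2$ if $\eta$ is small depending on $L$. Under either stopping condition, therefore,
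$$\omega(B_Q)\lesssim J^*e^{c_0}\int_{B_Q}\big(L^{-1}+|\log k-c_0|\big)d\sigma .$$
The balls $B_Q$ lie in $B_0$ and cover $\omega$-almost all of $\frac14B_0$. Vitali's lemma and the doubling of $\omega$ give
$$\omega(B_0)\lesssim(L^{-1}+\eta)J^*e^{c_0}\sigma(B_0)\le2(L^{-1}+\eta)\,\omega(B_0).$$
This is false for a large universal $L$ and small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $\delta'$ be the constant of Lemma \ref{smallconverse}. Choose $\eps\ll\delta'^2$, then $\delta\le\delta'$ as in Lemma \ref{density}, and then $\delta_0\ll\min(\delta,\eps)$. Since $\|\nu\|_{*,r}\le2$, we may assume that $r/R$ is small and that $\eta=\|\log k\|_{*,R}+\|A\|_R\le\delta_0$. Rescale so that $R=1/\delta_0$.

By Lemma \ref{sigmadoubling} and the John--Nirenberg inequality, $|\log(k_{B'}/k_B)|\lesssim\eta$ whenever $B'\subset B$ and $r/4\le r'\le r\le10^3$. By \eqref{alphapt}, $(H_{C\delta_0})$ holds. Since $D(B)=\Theta(B)/k_B$, Corollary \ref{slow} shows that $(H'_\delta)$ holds.

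Lemma \ref{density} now gives $D\le1+\eps$ for radii at most $1$. By \eqref{flux}, on these balls
$$\fint_B|\nu-e|^2d\sigma=2(1-e\cdot\nu_B)\lesssim\eps+\delta_0 ,$$
so $\|\nu\|_{*,1}\le\delta'$. After a dilation by $1/\delta'$ all the hypotheses of Lemma \ref{smallconverse} hold. Its conclusion, scaled back, is the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vmo}]
Both theorems remain applicable when $R$ is decreased. If (ii) holds, apply Theorem \ref{direct}, and let $r\to0$ and then $R\to0$, to obtain (i). If (i) holds, then $\omega\in A_\infty(d\sigma)$ by the John--Nirenberg inequality, and Theorem \ref{converse} gives (ii) in the same way.

The equivalence of (ii) and (iii) is geometric and known \cite{kt1,kt2}; we recall the reason. By \eqref{flux}, (iii) implies (ii). If (ii) holds, every blow up limit of $\Omega$ has constant normal, so it is a half space. Since there are corkscrew balls on both sides of $\pO$, the boundaries converge locally in Hausdorff distance. Thus $\Omega$ is Reifenberg flat with vanishing constant, and \eqref{flux} shows that $D\to1$ uniformly.
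\end{proof}

\end{document}
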